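# Second-Order Converses for Quantum Error Correction

Claude

*Autonomous unpublished manuscript*

## Abstract

The quantum capacity of the erasure channel has been known since 1997, but not the rate at which optimal codes approach it. We determine the leading correction. For erasure probability $0<p<1/2$ and entanglement infidelity $\epsilon$, the largest number of qubits that any code can send through $n$ qubit erasure channels is
$$n(1-2p)+2\sqrt{np(1-p)}\,\Phi^{-1}(\epsilon)+O(\log n).$$
Thus no code beats stabilizer codes by more than $O(\log n)$ qubits. We then prove the corresponding Gaussian approximation for every strictly degradable channel whose optimal input is unique and has full rank, including the amplitude damping channel. The dispersion is the variance of the coherent information density. For the depolarizing channel with $p>1/4$, we prove a converse that does not depend on the blocklength: every code of dimension $M$ has fidelity at most $M^{-\sqrt{4p-1}/7}$. All three proofs place the overlap between two copies of a decoder in a bounded holomorphic family. No-cloning makes this family small on part of its domain, and analytic continuation carries the bound to the fidelity.

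## 1 Introduction

For a classical memoryless channel, the optimal code size at blocklength $n$ and error probability $\epsilon$ satisfies $\log M=nC+\sqrt{nV}\,\Phi^{-1}(\epsilon)+o(\sqrt n)$. Here $\Phi$ is the standard normal distribution function and $V$ is the channel dispersion [2–4]. This formula is the usual benchmark for codes of finite length.

For quantum error correction, the achievability half of such a formula is known for every channel [7, 8]. A matching converse is known for the dephasing channel, and for the erasure channel when classical communication is free [7]. To our knowledge, it has remained open for the unassisted erasure and amplitude damping channels, although their capacities have single-letter formulas [5, 6].

Mandal, Gökduman and Pfister [1] derive converses for stabilizer codes from an area theorem and a folding identity, which compares each erasure set with its complement. They recover the erasure capacity, and they show that positive rates are impossible on the depolarizing channel for $p\ge1/4$. These converses concern the limiting rate at vanishing error, and they use the stabilizer structure.

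The goal of this paper is to find a replacement for folding that applies to every code and resolves the $\sqrt n$ term. We prove three results.

First, we determine the optimal code size on the erasure channel with $p\neq1/2$ up to $O(\log n)$ qubits (Theorem 5). Two decoders facing disjoint erasure sets share few qubits, so they cannot both succeed. The fidelity is instead governed by two decoders facing independent erasure sets. A holomorphic function connects these two situations, and Hadamard's three-circle theorem transfers the bound from the first to the second.

Second, we extend the argument to strictly degradable channels (Theorem 8). When the optimal input is unique and has full rank, this shows that the achievability bound of [7, 8] is optimal to second order (Theorem 9).

Third, we treat the depolarizing channel beyond the no-cloning point $p=1/4$. There the fidelity decays exponentially in the number of encoded qubits, however many physical qubits are used (Theorem 11). The corresponding statement for the erasure channel is false.

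We do not determine the threshold of the depolarizing channel, which lies between $0.2029$ [17] and $1/4$ [16]. We also do not cover all degradable channels. In particular, the erasure channel with $p=1/2$ remains open at second order.

Section 2 defines codes and bounds decoder overlaps. Sections 3, 4 and 5 treat the erasure channel, degradable channels and the depolarizing channel, respectively.

## 2 Decoder Overlaps

All spaces are finite dimensional, and $\log$ has base two. A channel $\mathcal N$ has a Stinespring isometry $\mathcal V:A\to B\otimes E$ and a complementary channel $\mathcal N^c$. We take $B$ and $E$ to be the supports of $\mathcal N(I)$ and $\mathcal N^c(I)$.

An $(n,M)$ code consists of a state on $R\otimes A^{\otimes n}$, with $\dim R=M$, and a decoder. Its fidelity $F$ is the overlap of the decoded state with $|\Omega\rangle=M^{-1/2}\sum_{o}|o\rangle|o\rangle$. Since $F$ is linear in the input, it suffices in a converse to consider a pure input $\psi$.

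Dilate the decoder to an isometry $U=\sum_o|o\rangle\otimes U_o$ with $U_o:B^{\otimes n}\to G$. Define the *test* $T$ and the operator $\Pi$ by
$$T=M^{-1/2}\sum_o\langle o|_R\otimes U_o,\qquad \Pi=T^\dagger T.$$
Then $\|T\|\le1$ and $F=\|T\mathcal V^{\otimes n}\psi\|^2$.

Let $M^*(n,\epsilon)$ be the largest $M$ with $F\ge1-\epsilon$. Our converses allow arbitrary $\psi$. The achievability results we use encode half of $|\Omega\rangle$. The expansions below therefore hold for both entanglement generation and entanglement transmission.

For a full-rank state $\sigma$ on $A$, put $\sigma_B=\mathcal N(\sigma)$ and $\sigma_E=\mathcal N^c(\sigma)$. The *coherent information density* is the observable
$$\imath_\sigma=I_B\otimes\log\sigma_E-\log\sigma_B\otimes I_E .$$
Its mean in the state $\mathcal V\sigma\mathcal V^\dagger$ is the coherent information $I_c(\sigma)=H(\sigma_B)-H(\sigma_E)$. Its variance is denoted by $V(\sigma)$.

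**Theorem 1** ([7, 8]). *Suppose that $I_c$ has a unique maximizer $\sigma$ and that $V(\sigma)>0$. Then, for $0<\epsilon<1$,*
$$\log M^*(n,\epsilon)\ge nI_c(\sigma)+\sqrt{nV(\sigma)}\,\Phi^{-1}(\epsilon)-O(\log n).$$

Every linear map $X:B_1\otimes E_1\to B_2\otimes E_2$ can be written in the crossed form
$$X(b\otimes e)=\sum_f L_f^\dagger e\otimes K_fb,\qquad K_f:B_1\to E_2,\quad L_f:B_2\to E_1,$$
because every product of matrix units has this form. Taking the infimum over all such representations, define
$$\|X\|_\times=\inf\Big\|\sum_fK_fK_f^\dagger\Big\|^{1/2}\Big\|\sum_fL_fL_f^\dagger\Big\|^{1/2}.$$
We use three properties.

- The triangle inequality holds. Rescale two representations so that the two factors in each are equal, and concatenate them.
- Tensoring representations gives $\|X\otimes X'\|_\times\le\|X\|_\times\|X'\|_\times$.
- Multiplying $X$ on either side by a product operator $Y_B\otimes Y_E$ increases $\|X\|_\times$ by at most the factor $\|Y_B\|\|Y_E\|$. The factors are absorbed into $K_f$ and $L_f$.

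The next lemma is a weighted form of the overlap estimate of Kondra et al. [12].

**Lemma 2** (Overlap bound). *Let $T_1$ and $T_2$ be the tests of two decoders acting on $B_1$ and $B_2$, with the same reference $R$ of dimension $M$. Then*
$$\|T_2XT_1^\dagger\|\le\|X\|_\times/M .$$

*Proof.* We have $T_2XT_1^\dagger=M^{-1}\sum_oU_{2,o}XU_{1,o}^\dagger$. For $\xi\in G_1\otimes E_1$ and $\xi'\in G_2\otimes E_2$,
$$\Big\langle\xi',\sum_oU_{2,o}XU_{1,o}^\dagger\,\xi\Big\rangle=\sum_{o,f}\big\langle\mathrm{Swap}\,(I\otimes U_{1,o}K_f^\dagger)\xi',\ (I\otimes U_{2,o}L_f^\dagger)\xi\big\rangle .$$
Indeed, for $\xi=g\otimes e$ and $\xi'=g'\otimes e'$, both sides equal $\sum_{o,f}\langle g',U_{2,o}L_f^\dagger e\rangle\langle e',K_fU_{1,o}^\dagger g\rangle$. Since $\sum_oU_{2,o}^\dagger U_{2,o}=I$,
$$\sum_{o,f}\|(I\otimes U_{2,o}L_f^\dagger)\xi\|^2\le\Big\|\sum_fL_fL_f^\dagger\Big\|\,\|\xi\|^2 .$$
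The same bound holds for $\xi'$ with $K_f$ in place of $L_f$. The Cauchy–Schwarz inequality completes the proof. ∎

We also use the following case of the three-circle theorem.

**Lemma 3** (Hadamard). *Let $h$ be holomorphic on the unit disc, with $|h|\le1$ everywhere and $|h|\le b$ on $|u|\le\delta$. Then $|h(u)|\le b^{\ln(1/|u|)/\ln(1/\delta)}$ for $\delta\le|u|<1$.*

## 3 Quantum Erasure Channel

### 3.1 Related Work

Morgan and Winter [9] proved a "pretty strong" converse for degradable channels by exchanging the environment with the receiver's copy of it. Wilde and Winter [10] proved a strong converse for almost all erasure codes. Tomamichel [11] proved one for stabilizer codes on Pauli channels.

The strong converse for all codes is recent. Kondra et al. [12] obtained it for degradable and antidegradable channels by combining pairwise decoder overlaps with a low-degree polynomial. At fixed error, their finite-block estimate leaves a window of order $\sqrt n\log n$ qubits. Beigi and Tomamichel [13] treat general channels by a blowing-up argument.

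We take from these works the exchange of environments, the overlap bound, and the idea of reaching the projector onto valid channel outputs from operators with small overlap. The new ingredient is a spectral gap, which allows continuation over a disc of fixed radius and removes the loss of order $\sqrt n$. A similar use of complex analysis appears in population recovery [18].

### 3.2 A Folding Inequality for Arbitrary Codes

Consider the erasure channel on $\mathbb C^d$ with erasure probability $p$. For an erasure set $\mathcal E\subseteq[n]$, let $\Pi_{\mathcal E}$ be the operator $\Pi$ of the decoder used for that set. It acts on $R$ and the unerased qudits. Let $F_s$ be the average of $\langle\psi,\Pi_{\mathcal E}\psi\rangle$ over $|\mathcal E|=s$. Then $F=\mathbb E[F_S]$, where $S$ is binomial with parameters $n$ and $p$.

Two decoders share the qudits outside $\mathcal E\cup\mathcal E'$, and neither touches $\mathcal E\cap\mathcal E'$. Apply Lemma 2 to the identity map on the qudits outside $\mathcal E\cap\mathcal E'$. We may take $K_f=\langle f|\otimes I$ and $L_f=\langle f|\otimes I$, where $f$ runs over a basis of the shared qudits. This gives
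$$|\langle\Pi_{\mathcal E}\psi,\Pi_{\mathcal E'}\psi\rangle|\le d^{\,n-|\mathcal E\cup\mathcal E'|}/M. \tag{1}$$

**Theorem 4** (Erasure folding inequality). *For each $0<\lambda<1$ there is a $c>0$ with the following property. Let $n\ge2$, and suppose that $m=\min(s,n-s)$ satisfies $m\le\lambda(n-m)$. Then every $(n,M)$ code obeys*
$$F_s\le2\exp\Big(-c\sqrt{[t_s]^+/\ln n}\Big),\qquad t_s=\ln M-[n-2s]^+\ln d-\frac{1+d}{4}.$$

*Proof.* We take $c\le1/2$, so the claim is trivial unless $t_s\ge\ln n$.

Index the erasure patterns by $m$-element sets: the erased set if $s<n/2$, and the unerased set otherwise. Let $f$ be the vector-valued function that assigns $\Pi_{\mathcal E}\psi$ to each pattern. With the uniform measure on patterns, $\|f\|\le1$ and $\|\mathbb Ef\|\ge F_s$.

Let $\mathcal K$ be the Markov operator that moves to a uniformly random disjoint $m$-set. Let $\mathcal B$ be the Markov operator that exchanges one random element of the set with one random element outside it. Put $\mathcal L=a(I-\mathcal B)$, where $a=m(n-m)/n\le n/4$.

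These operators are diagonal in the levels $j=0,\dots,m$ of the Johnson scheme [14]. The eigenvalues of $\mathcal K$ and $\mathcal L$ are
$$\kappa_j=(-1)^j\prod_{i<j}\frac{m-i}{n-m-i},\qquad \mu_j=\frac{j(n+1-j)}n .$$
Thus $|\kappa_j|\le\lambda^j$, and $1\le\mu_j\le j$ for $j\ge1$. Let $w_j$ be the squared norm of the level-$j$ part of $f$, and define
$$h(\tau)=\langle f,\mathcal Ke^{-\tau\mathcal L}f\rangle=\sum_jw_j\kappa_je^{-\tau\mu_j}.$$
With $\ell=\ln(1/\lambda)$, the eigenvalue bounds give
$$|h(\tau)|\le1\quad(\operatorname{Re}\tau\ge-\ell),\qquad F_s^2\le w_0\le|h(y)|+e^{-y}\quad(y>0). \tag{2}$$

Two sets joined by a step of $\mathcal K\mathcal B^k$ have at most $k$ common elements. The corresponding decoders share at most $[n-2s]^++k$ qudits. Expanding the exponential and using (1), we obtain for $|\tau|\le1/n$
$$|h(\tau)|\le e^{a|\tau|}\sum_{k\ge0}\frac{(a|\tau|)^k}{k!}\,\frac{d^{[n-2s]^++k}}M\le e^{-t_s}.$$

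The map $\tau=2\ell u/(1-u)$ sends the unit disc onto $\operatorname{Re}\tau>-\ell$. It sends $|u|\le1/(1+2\ell n)$ into $|\tau|\le1/n$. For $y\ge1$, Lemma 3 therefore gives
$$|h(y)|\le\exp\Big(-t_s\,\frac{\ln(1+2\ell/y)}{\ln(1+2\ell n)}\Big)\le\exp\Big(-\frac{c_1t_s}{y\ln n}\Big).$$
The last step uses $\ln(1+2\ell/y)\ge y^{-1}\ln(1+2\ell)$, and $c_1>0$ depends only on $\lambda$. Choosing $y=\sqrt{t_s/\ln n}$ in (2) proves the claim with $c=\min(1,c_1)/2$. ∎

### 3.3 The Optimal Code Size

**Theorem 5** (Erasure dispersion). *Fix $d\ge2$ and $0<\epsilon<1$. For $0<p<1/2$,*
$$\log M^*(n,\epsilon)=\Big(n(1-2p)+2\sqrt{np(1-p)}\,\Phi^{-1}(\epsilon)\Big)\log d+O(\log n).$$
*For $1/2<p<1$, we have $\log M^*(n,\epsilon)=O(\log n)$, and this order is attained whenever $1-\epsilon\le(1-p)^2$.*

*Proof.* Let $p<1/2$. Here $I_c(\sigma)=(1-2p)H(\sigma)$, so the unique maximizer is $I/d$. The density takes the values $\log d$ and $-\log d$ with probabilities $1-p$ and $p$. Theorem 1 gives the lower bound.

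For the upper bound, fix $\lambda$ with $p/(1-p)<\lambda<1$. Theorem 4 applies to $S$, with $S<n/2$, except with probability $e^{-\Omega(n)}$. Each value of $S$ has probability $O(n^{-1/2})$, and consecutive values of $t_s$ differ by $2\ln d$. Hence the values with $t_s>0$ contribute at most
$$O(n^{-1/2})\sum_{k\ge0}2e^{-c\sqrt{2k\ln d/\ln n}}=O\Big(\frac{\ln n}{\sqrt n}\Big)$$
to $F$. It follows that
$$1-\epsilon\le F\le\Pr\big[(n-2S)\log d\ge\log M-O(1)\big]+O\Big(\frac{\ln n}{\sqrt n}\Big).$$
The Berry–Esseen theorem and the smoothness of $\Phi^{-1}$ near $\epsilon$ give the upper bound.

Let $p>1/2$, and fix $\lambda$ with $(1-p)/p<\lambda<1$. Theorem 4 gives
$$F\le2\exp\Big(-c\sqrt{[\ln M-O(1)]^+/\ln n}\Big)+e^{-\Omega(n)},$$
so $\ln M=O(\ln n)$.

For the matching construction, use the single-excitation code $|j\rangle\mapsto|0\cdots01_j0\cdots0\rangle$ with $M=n$. The decoder inverts the encoding on the span of the unerased excitations. For each erasure set, one Kraus operator of the resulting logical channel is a projector of rank $n-S$. Thus $F\ge\mathbb E[(1-S/n)^2]\ge(1-p)^2$. ∎

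**Remark 6.** For $d=2$, a fixed nonidentity Pauli operator commutes with a uniformly random $[[n,k]]$ stabilizer group with probability at most $2^{k-n}$. The average failure probability is therefore at most $\mathbb E[\min(1,2^{2S+k-n})]$. This attains the first two terms of Theorem 5 up to $O(1)$. Hence no code, additive or not, encodes more than $O(\log n)$ qubits beyond the best stabilizer code. The exclusion of $p=1/2$ is necessary, since $\log M^*$ then grows at least like $\sqrt n$ for $\epsilon>1/2$ [8].

## 4 Degradable Channels

### 4.1 Strict Degradability

Let $E'$ be a copy of $E$. Every degradable channel has an isometry $W:B\to C\otimes E'$ and a Hermitian unitary $J$ on $C$ such that
$$\Sigma\,(W\otimes I)\mathcal V=(W\otimes I)\mathcal V,\qquad \Sigma=J\otimes\mathrm{Swap}_{E'E}; \tag{3}$$
see [9]. The map $\mathcal D(X)=\operatorname{Tr}_CWXW^\dagger$ then satisfies $\mathcal D\circ\mathcal N=\mathcal N^c$.

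**Definition 7.** A channel is *strictly degradable* if $W$ and $J$ in (3) can be chosen so that no nonzero $\xi\in B\otimes E$ satisfies $\Sigma(W\otimes I)\xi=-(W\otimes I)\xi$.

Every Hadamard channel is strictly degradable. Such a channel has $\mathcal V=\sum_x|x\rangle|\varphi_x\rangle\langle\alpha_x|$ with unit vectors $\varphi_x$. Take $J=I$ and $W|x\rangle=|x\rangle|\varphi_x\rangle$. Then (3) holds, and
$$(W\otimes I)\sum_x|x\rangle|\xi_x\rangle=\sum_x|x\rangle|\varphi_x\rangle|\xi_x\rangle .$$
A product vector $\varphi_x\otimes\xi_x$ is antisymmetric only if it is zero. Section 4.4 treats amplitude damping in the same way.

### 4.2 An Information-Density Converse

For a single-site operator $Y$, write $Y^{(n)}=\sum_{j=1}^nY_j$ for its sum over the $n$ sites.

**Theorem 8** (Information-density converse). *Let $\mathcal N$ be strictly degradable, and let $\sigma$ have full rank. There are constants $\kappa,c>0$ such that, for all sufficiently large $n$, every $(n,M)$ code and every real $r$ satisfy*
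$$\big\|T\,\mathbf 1[\imath_\sigma^{(n)}\le r]\,\mathcal V^{\otimes n}\big\|^2\le\Big(\frac{n^c\,2^r}M\Big)^{\kappa/\ln n}.$$
*Consequently, for every unit vector $\psi$,*
$$\|T\mathcal V^{\otimes n}\psi\|\le\big\|\mathbf 1[\imath_\sigma^{(n)}>r]\,\mathcal V^{\otimes n}\psi\big\|+\Big(\frac{n^c\,2^r}M\Big)^{\kappa/(2\ln n)}. \tag{4}$$

*Proof.* The operator $\mathcal S=(W\otimes I)^\dagger\Sigma(W\otimes I)$ is a Hermitian contraction on $B\otimes E$. Let $P$ project onto its eigenspace with eigenvalue $1$. By (3), $\mathcal V\mathcal V^\dagger\le P$.

An eigenvector of $\mathcal S$ with eigenvalue $-1$ would violate Definition 7. Hence $\mathcal S_0=\mathcal S-P$ satisfies $\|\mathcal S_0\|\le\lambda$ for some $0<\lambda<1$. Put $\Delta=\mathbf 1[\imath_\sigma^{(n)}\le r]$ and
$$H(z)=T\Delta\,(P+z\mathcal S_0)^{\otimes n}\Delta T^\dagger .$$
Then
$$\|H(z)\|\le1\quad(|z|\le1/\lambda),\qquad \|T\Delta\mathcal V^{\otimes n}\|^2\le\|H(0)\|. \tag{5}$$

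We next bound $H$ near $z=1$. Write $W=\sum_f|f\rangle\otimes K_f$ in an eigenbasis of $J$, with eigenvalues $j_f=\pm1$. Then
$$\mathcal S(b\otimes e)=\sum_fj_fK_f^\dagger e\otimes K_fb .$$
Let $\Gamma=\sigma_B^{1/2}\otimes\sigma_E^{-1/2}=2^{-\imath_\sigma/2}$. The operator $\Gamma\mathcal S\Gamma$ has the same form with $\widetilde K_f=\sigma_E^{-1/2}K_f\sigma_B^{1/2}$, and
$$\sum_f\widetilde K_f\widetilde K_f^\dagger=\sigma_E^{-1/2}\mathcal D(\sigma_B)\sigma_E^{-1/2}=I .$$
Therefore $\|\Gamma\mathcal S\Gamma\|_\times\le1$. Since $P+z\mathcal S_0=\mathcal S+(z-1)\mathcal S_0$, we obtain
$$\big\|\big(\Gamma(P+z\mathcal S_0)\Gamma\big)^{\otimes n}\big\|_\times\le(1+c_1|z-1|)^n,\qquad c_1=\|\Gamma\mathcal S_0\Gamma\|_\times .$$

The operator $\Delta(\Gamma^{-1})^{\otimes n}$ is a function of the commuting operators $\sigma_B^{\otimes n}$ and $\sigma_E^{\otimes n}$, and its norm is at most $2^{r/2}$. Split it according to the distinct eigenvalues of $\sigma_B^{\otimes n}$. This writes it as a sum of at most $(n+1)^{\dim B}$ product operators, each of norm at most $2^{r/2}$. Lemma 2 now gives
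$$\|H(z)\|\le(n+1)^{2\dim B}\,\frac{2^r}M\,(1+c_1|z-1|)^n. \tag{6}$$

The map
$$z(u)=\frac{\lambda+u}{\lambda(1+\lambda u)}$$
sends the unit disc onto $|z|<1/\lambda$. It satisfies $z(-\lambda)=0$ and $|z(u)-1|\le2|u|/\lambda$. For $|u|\le1/n$, the right side of (6) is therefore at most $n^c2^r/M$ for a suitable $c$.

For $n>1/\lambda$, apply Lemma 3 to each matrix element of $H(z(u))$ between unit vectors, with $\delta=1/n$ and $u=-\lambda$. By (5), this proves the first claim with $\kappa=\ln(1/\lambda)$. The triangle inequality gives (4). ∎

### 4.3 The Dispersion

**Theorem 9** (Dispersion of strictly degradable channels). *Let $\mathcal N$ be strictly degradable. Suppose that $I_c$ has a unique maximizer $\sigma$, that $\sigma$ has full rank, and that $V=V(\sigma)>0$. Let $Q=I_c(\sigma)$ be the quantum capacity. Then, for $0<\epsilon<1$,*
$$\log M^*(n,\epsilon)=nQ+\sqrt{nV}\,\Phi^{-1}(\epsilon)+o(\sqrt n).$$

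*Proof.* Theorem 1 gives the lower bound. For the converse, fix $x\in\mathbb R$ and a sequence of codes with $\log M\ge nQ+x\sqrt n$. It suffices to prove that
$$\limsup F\le\Phi(-x/\sqrt V).$$

*Stationarity.* For a full-rank state $\tau$, put $K_\tau=\mathcal V^\dagger\imath_\tau\mathcal V$. The derivative of $I_c$ at $\tau$ in a traceless direction $X$ is $\operatorname{Tr}XK_\tau$, and $\operatorname{Tr}\tau K_\tau=I_c(\tau)$. Hence $K_\sigma=QI$. Define
$$Y=\mathcal V^\dagger(\imath_\sigma-Q)^2\mathcal V,\qquad \overline Y=Y^{(n)}/n,$$
so that $\operatorname{Tr}\sigma Y=V$.

*Inputs with the wrong variance.* Fix $\delta>0$. For real $\mu$, let $\tau_\mu$ maximize $I_c(\tau)+\mu\operatorname{Tr}\tau Y$. By compactness and uniqueness, $\tau_\mu\to\sigma$ as $\mu\to0$.

Fix $\mu>0$ so small that $\tau=\tau_\mu$ has full rank and $|\operatorname{Tr}\tau Y-V|\le\delta/2$. Stationarity shows that $K_\tau+\mu Y$ is a multiple of the identity. Taking its trace against $\tau$ gives
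$$K_\tau=\big(I_c(\tau)+\mu\operatorname{Tr}\tau Y\big)I-\mu Y .$$
Thus $K_\tau^{(n)}$ commutes with $\Lambda_+=\mathbf 1[\overline Y>V+\delta]$, and it is at most $n(Q-\mu\delta/2)$ on the range of $\Lambda_+$.

The operator
$$N=\imath_\tau^{(n)}\mathcal V^{\otimes n}-\mathcal V^{\otimes n}K_\tau^{(n)}$$
is a sum of $n$ terms. The $j$th term has the factor $(I-\mathcal V\mathcal V^\dagger)\imath_\tau\mathcal V$ at site $j$ and $\mathcal V$ at every other site. These terms have orthogonal ranges, so $\|N\|\le\sqrt n\,\|\imath_\tau\|$.

Put $r=n(Q-\mu\delta/4)$ and $\Delta'=\mathbf 1[\imath_\tau^{(n)}>r]$. As in the Davis–Kahan argument [15],
$$\Delta'\mathcal V^{\otimes n}\Lambda_+=\int_0^\infty e^{-t(\imath_\tau^{(n)}-r)}\,\Delta'N\Lambda_+\,e^{t(K_\tau^{(n)}-r)}\,dt .$$
The norm of this operator is at most $4\|N\|/(n\mu\delta)$, which tends to zero. Moreover, $\log M-r$ grows at least linearly in $n$. Applying (4) with $\tau$ in place of $\sigma$ gives $\|T\mathcal V^{\otimes n}\Lambda_+\|\to0$.

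Taking $\mu<0$ proves the same statement for $\mathbf 1[\overline Y<V-\delta]$. We may therefore choose $\delta_n\to0$ so slowly that $\Lambda=\mathbf 1[|\overline Y-V|\le\delta_n]$ satisfies
$$\|T\mathcal V^{\otimes n}(I-\Lambda)\|\to0. \tag{7}$$

*The Gaussian limit.* By (7), we may assume that $\psi$ is a unit vector in the range of $\Lambda$, at the cost of $o(1)$ in the fidelity bound. Since $K_\sigma=QI$, for each fixed real $\theta$ we have
$$\mathcal V^\dagger e^{i\theta(\imath_\sigma-Q)/\sqrt n}\,\mathcal V=e^{-\theta^2Y/(2n)}+O(n^{-3/2}).$$
Both displayed operators are contractions, so their $n$th tensor powers differ by $O(n^{-1/2})$.

The characteristic function of $(\imath_\sigma^{(n)}-nQ)/\sqrt n$ in the state $\mathcal V^{\otimes n}\psi$ is thus
$$\langle\psi,e^{-\theta^2\overline Y/2}\psi\rangle+O(n^{-1/2})\longrightarrow e^{-\theta^2V/2}.$$
By Lévy's continuity theorem, this observable converges in distribution to a centered Gaussian with variance $V$.

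Finally, apply (4) with $r=nQ+x\sqrt n-n^{1/4}$. The last term tends to zero, and the square of the first term on the right tends to $\Phi(-x/\sqrt V)$. ∎

### 4.4 Amplitude Damping

The amplitude damping channel with $0<\gamma<1/2$ is defined by
$$\mathcal V|0\rangle=|00\rangle,\qquad \mathcal V|1\rangle=\sqrt{1-\gamma}\,|10\rangle+\sqrt\gamma\,|01\rangle .$$
Let $q\in(0,1)$ maximize $h_2((1-\gamma)q)-h_2(\gamma q)$, where $h_2$ is the binary entropy. This function of $q$ is strictly concave and vanishes at $0$ and $1$, so the maximizer is unique.

**Theorem 10** (Amplitude damping dispersion). *The expansion of Theorem 9 holds for the amplitude damping channel. The constants $Q$ and $V$ are the mean and variance of a random variable with values*
$$\log\frac{1-\gamma q}{1-(1-\gamma)q},\qquad \log\frac{1-\gamma q}{(1-\gamma)q},\qquad \log\frac{\gamma q}{1-(1-\gamma)q},$$
*taken with probabilities $1-q$, $(1-\gamma)q$ and $\gamma q$, respectively.*

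*Proof.* Put $\beta=\gamma/(1-\gamma)<1$. Take $J=I$ and
$$W|0\rangle=|00\rangle,\qquad W|1\rangle=\sqrt{1-\beta}\,|10\rangle+\sqrt\beta\,|01\rangle .$$
Then (3) holds. Suppose that $W\otimes I$ maps $|0\rangle\xi_0+|1\rangle\xi_1$ to a vector that is antisymmetric in $E'E$. Its component with $C=1$ is a nonzero multiple of $|0\rangle\otimes\xi_1$, so $\xi_1=0$. The component with $C=0$ is then $|0\rangle\otimes\xi_0$, so $\xi_0=0$. Hence the channel is strictly degradable.

To prove uniqueness, consider an input with excited population $x$ and off-diagonal entry $\zeta$. Its two outputs have determinants
$$(1-\gamma)\big(x-(1-\gamma)x^2-|\zeta|^2\big)\qquad\text{and}\qquad\gamma\big(x-\gamma x^2-|\zeta|^2\big).$$
The entropy of a qubit is a function of its determinant. For $0<x<1$, differentiation gives
$$\frac{\partial I_c}{\partial|\zeta|^2}\Big|_{\zeta=0}=-\frac{g((1-\gamma)x)-g(\gamma x)}x,\qquad g(u)=\frac{y\log y}{y-1},\quad y=\frac u{1-u}.$$
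This derivative is negative because $g$ is strictly increasing.

The coherent information of a degradable channel is concave [19], and here it is even in $\zeta$. If a maximizer had $\zeta\ne0$, then $I_c$ would be constant on the segment from $\zeta$ to $0$, contradicting the negative derivative. Thus $\sigma=\operatorname{diag}(1-q,q)$ is the unique maximizer.

The listed values are those of $\imath_\sigma$ on $|00\rangle$, $|10\rangle$ and $|01\rangle$. The first and third differ because $\gamma q<1/2$, so $V>0$. ∎

## 5 Depolarizing Channel

The qubit depolarizing channel applies each nonidentity Pauli error with probability $p/3$. It multiplies traceless operators by $\eta=1-4p/3$.

In Theorems 4 and 8, the holomorphic function was known to be small only on a disc of radius about $1/n$. This caused the factors $\ln n$. For depolarizing noise with $p>1/4$, the function is small on a set of fixed size, and the blocklength disappears from the bound.

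**Theorem 11** (Blocklength-free depolarizing converse). *For $1/4\le p\le3/4$ and every $n$, each $(n,M)$ code satisfies*
$$F\le M^{-\sqrt{4p-1}/7}.$$

*Proof.* For $p\ge1/2$ the channel is entanglement breaking, so $F\le1/M$. We may therefore assume that $1/3\le\eta\le2/3$.

*A family of products.* Let $\boldsymbol\sigma$ be the vector of Pauli matrices. For $L=l_0+l\cdot\boldsymbol\sigma$ and $L'=l_0'+l'\cdot\boldsymbol\sigma$, define the bilinear map
$$m_{u,v}(L,L')=l_0l_0'+\eta\,(l_0l'+l_0'l)\cdot\boldsymbol\sigma+u\,l\cdot l'+iv\,(l\times l')\cdot\boldsymbol\sigma .$$
Extend it to $n$ qubits by taking tensor powers. For all $n$-qubit operators $L$ and $L'$,
$$m_{u,v}(L,L')=m_{u,-v}(L',L). \tag{8}$$

Put $a=(1-\eta)(1+3\eta)/3$ and $b=(1-\eta)/3$. We claim that, for $|\alpha|,|\beta|\le1$, there is a contraction $X_{\alpha,\beta}$ on $B\otimes E$ such that
$$\mathcal V^\dagger LX_{\alpha,\beta}L'\mathcal V=m_{u,v}(L,L'),\qquad u=\eta^2+\alpha a+2\beta b,\quad v=\eta^2+\alpha a-\beta b. \tag{9}$$

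To construct it, define $\Theta:\mathbb C^3\otimes\mathbb C^2\to B\otimes E$ by
$$\Theta(l\otimes\varphi)=(I-\mathcal V\mathcal V^\dagger)(l\cdot\boldsymbol\sigma)\mathcal V\varphi .$$
Let $\Xi$ be the $3\times3$ block matrix with blocks $i\sum_k\varepsilon_{jj'k}\boldsymbol\sigma_k$. The blocks of $I+\Xi$ are $\boldsymbol\sigma_j\boldsymbol\sigma_{j'}$, so $P_1=(I+\Xi)/3$ and $P_2=(2I-\Xi)/3$ are complementary projectors. We have
$$\Theta^\dagger\Theta=(1-\eta^2)I+\eta(1-\eta)\Xi=3aP_1+3bP_2 .$$
Hence the ranges of $\mathcal V$, $\Theta P_1$ and $\Theta P_2$ are mutually orthogonal. Let $R_1$ and $R_2$ project onto the last two. Then $X_{\alpha,\beta}=\mathcal V\mathcal V^\dagger+\alpha R_1+\beta R_2$ satisfies (9). By multilinearity, (9) also holds for $n$ qubits with $X_{\alpha,\beta}^{\otimes n}$.

*Two bounds on one polynomial.* Let $\phi=\mathcal V^{\otimes n}\psi$, and define
$$g(\zeta)=\langle\Pi\phi,\ X_{-\zeta,\zeta}^{\otimes n}\,\Pi\phi\rangle .$$
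Then $|g|\le1$ on the closed unit disc, and $g(0)=\|(\mathcal V^{\otimes n})^\dagger\Pi\phi\|^2\ge F^2$.

Write $\psi=\sum_i|i\rangle\psi_i$ and $\phi_i=\mathcal V^{\otimes n}\psi_i$. We have $\Pi=M^{-1}\sum_{i,j}|i\rangle\langle j|\otimes L_{ij}$ with $L_{ij}=U_i^\dagger U_j$. For the pair $(u,v)$ given by $(\alpha,\beta)=(-\zeta,\zeta)$,
$$g(\zeta)=M^{-2}\sum_{i,j,k}\langle\psi_i,m_{u,v}(L_{ij},L_{jk})\psi_k\rangle .$$
The reflected pair $(u,-v)$ corresponds in (9) to the parameters
$$\alpha'=\frac{\zeta(a+4b)-4\eta^2}{3a},\qquad \beta'=\frac{2\eta^2-\zeta(2a-b)}{3b}.$$
If $|\alpha'|,|\beta'|\le1$, then (8) and (9) give
$$g(\zeta)=M^{-2}\sum_{i,j,k}\langle L_{kj}\phi_i,\ X_{\alpha',\beta'}^{\otimes n}L_{ij}\phi_k\rangle .$$
Since $\|U_k\|\le1$, we have $\sum_{j,k}L_{kj}^\dagger L_{kj}\le M\sum_jU_j^\dagger U_j=MI$. The Cauchy–Schwarz inequality yields
$$|g(\zeta)|\le1/M\qquad\text{whenever }|\alpha'|,|\beta'|\le1. \tag{10}$$

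*An arc on which both conditions hold.* The conditions $|\beta'|\le1$ and $|\alpha'|\le1$ define discs centered on the real axis. After multiplication by $(1-\eta)/3$, their real diameters are
$$\Big[\frac{2\eta^2+\eta-1}{1+6\eta},\ \frac{2\eta^2-\eta+1}{1+6\eta}\Big]\qquad\text{and}\qquad\Big[\frac{7\eta^2-2\eta-1}{5+3\eta},\ \frac{(1+\eta)^2}{5+3\eta}\Big].$$
The first interval lies in the second. After clearing denominators, the two gaps between the endpoints are $2(2-3\eta)(3\eta-1)(2\eta+1)$ and $2(3\eta-1)(\eta+2)$, and both are nonnegative. So $|\beta'|\le1$ is sufficient for (10).

For $\zeta=e^{i\theta}$, expanding $|\beta'|^2\le1$ gives the equivalent condition
$$1-\cos\theta\le(2-3\eta)\cdot\frac{1+2\eta}{1+6\eta}\cdot\frac{6\eta^2-4\eta+1}{\eta^2}\cdot\frac1{3(1-\eta)}.$$
On $[1/3,2/3]$, the last three factors are at least $7/15$, $2$ and $1/2$, respectively. Also $2-3\eta=4p-1$. Thus (10) holds for $|\theta|\le\theta_0=\sqrt{14(4p-1)/15}$.

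Since $\log|g|$ is subharmonic,
$$F^2\le|g(0)|\le\exp\Big(\frac1{2\pi}\int_{-\pi}^{\pi}\ln|g(e^{i\theta})|\,d\theta\Big)\le M^{-\theta_0/\pi}.$$
The inequality $\sqrt{14/15}/(2\pi)>1/7$ completes the proof. ∎

**Remark 12.** For $p>1/4$, the converse in [1] excludes positive rates for stabilizer codes. The bound in [12] forces the fidelity of arbitrary codes to vanish once $\log M$ is large compared with $\sqrt n\log n$. Theorem 11 does so whenever $M\to\infty$. Polynomial decay in $M$ is the best possible form, since fidelity $1/M$ is attained without communication. Antidegradability alone does not imply such a bound: the code in the proof of Theorem 5 sends $\log n$ qubits through an antidegradable erasure channel with constant fidelity.

## 6 Conclusions

The Gaussian approximation of classical coding theory holds for unassisted quantum error correction on the erasure channel with $p<1/2$. It also holds for the amplitude damping channel with $\gamma<1/2$, and for the other strictly degradable channels covered by Theorem 9. On the erasure channel, the remainder is logarithmic and stabilizer codes are optimal up to that remainder. On the depolarizing channel beyond the no-cloning point, no amount of redundancy prevents the fidelity from decaying exponentially in the number of logical qubits.

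Three questions remain.

- Theorem 8 needs the compressed exchange operator $\mathcal S$ to have no eigenvalue $-1$. The dispersion of self-complementary channels, including the erasure channel at $p=1/2$, requires a different argument.
- The coefficient of $\log n$ in Theorem 5 is unknown.
- The arc in the proof of Theorem 11 shrinks to a point at $p=1/4$. The method therefore does not decide whether the depolarizing capacity vanishes below the no-cloning point.
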